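\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
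\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\LL}{{}^L}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\tri}{\mathrm{tri}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\dif}{\mathrm{dif}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pg}{(\varphi,\Gamma)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\coker}{coker}

\title{The Local Companion Points Conjecture for Reductive Groups}
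\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all points of the trianguline variety of an arbitrary connected reductive group over a $p$-adic field. A pair $(r,\delta)$ lies on it if and only if $r$ has a triangulation whose parameter is strongly linked to $\delta$. Nothing is assumed about $\delta$ or about the Hodge--Tate--Sen weights of $r$, and the group need not be split. Qian proved such a description for $GL_n$ when the weights are regular and $\delta$ is sufficiently generic. The main ingredient is a dimension bound, which we derive from a quadratic presentation of a Tannakian group and from Kempf's theory of instability.
\end{abstract}

\maketitle

\section{Introduction}

Distinct points of an eigenvariety can carry the same Galois representation. They are then called companion points. For groups that look like $GL_n$ at $p$, Breuil \cite[Conjecture 6.5]{Br} and Hansen \cite[Conjecture 1.2.5]{Han} predicted the full list of them from the restriction of the representation to the decomposition groups above $p$. The local counterpart of an eigenvariety is the trianguline variety of \cite{BHS1}, and the same question can be asked about it. It makes sense for every reductive group. In this paper we answer it for every reductive group and at every point.

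We begin with split groups. Let $K/\Q_p$ be a finite extension, $L$ a large finite extension of $\Q_p$ with residue field $k_L$, and $\Sigma=\Hom(K,L)$. Let $G_0\supset B_0\supset T_0$ be a split connected reductive group over $\mathcal O_L$, a Borel subgroup and a split maximal torus. Put $G=G_0^\Sigma$, $B=B_0^\Sigma$, $T=T_0^\Sigma$. Fix a continuous $\overline r:G_K\to G_0(k_L)$, and let $\mathfrak X_{\overline r}$ be the generic fiber of its framed deformation ring. Let $\cT$ be the rigid space of continuous homomorphisms $\delta:K^\times\to T_0$. Such a $\delta$ has a weight $\wt(\delta)=(\wt_\tau(\delta))_\tau\in\ft=\Lie T$. We call $\delta$ \emph{generic} if $\mu(\wt(\delta))\notin\Z$ for every nonzero $\mu\in X^*(T)$. A triangulation of $r\in\mathfrak X_{\overline r}$ is a reduction of $D_\rig(r)$ to $B_0$, and its parameter is a point of $\cT$.

\begin{definition}\label{def:xtri}
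Let $U_\tri\subset\mathfrak X_{\overline r}\times\cT$ be the set of $(r,\delta)$ such that $r$ has a triangulation with parameter $\delta$. Let $U_\tri^\gen$ be the subset where $\delta$ is generic. The trianguline variety $X_\tri(\overline r)$ is the Zariski closure of $U_\tri^\gen$.
\end{definition}

The definitions in \cite{BHS1,BHS,Qian} for $GL_n$, and those of de Daruvar and of Conti--Moakher--Quast \cite{CMQ} for split groups, take the closure of various sets lying between $U^\gen_\tri$ and $U_\tri$. We will see that all such sets have the same closure.

Let $\alpha$ be a positive root of $G_0$ and let $\tau\in\Sigma$. If $\alpha(\wt_\tau(\delta))=-m$ is a negative integer, we may multiply $\delta$ by $z\mapsto\alpha^\vee(\tau(z))^m$. This reflects the $\tau$-weight in the wall of $\alpha$. We write $\delta'\uparrow\delta$, and say that $\delta'$ is \emph{strongly linked} to $\delta$, if a possibly empty sequence of such moves leads from $\delta'$ to $\delta$. The predictions of Breuil and Hansen suggest the following local statement.

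\begin{conj}\label{conj}
For a point $z=(r,\delta)$ of $\mathfrak X_{\overline r}\times\cT$, the following are equivalent.
\begin{enumerate}
\item $z$ lies on $X_\tri(\overline r)$.
\item $r$ has a triangulation whose parameter $\delta'$ satisfies $\delta'\uparrow\delta$.
\end{enumerate}
\end{conj}

For $GL_n$ and regular integral weights this is \cite[Conjecture 1.2]{Qian}. The formulation there uses a Steinberg variety, and Remark \ref{rem:compare} compares the two.

Most earlier work concerns $GL_n$. Breuil, Hellmann and Schraen \cite[Theorem 4.2.3]{BHS} treated crystalline $r$ with regular weights and generic Frobenius eigenvalues. Wu \cite{Wu} allowed non-regular weights in that setting, and He \cite{He} studied semistable $r$ of Steinberg type. Qian \cite[Theorem 4.13]{Qian} dropped the crystalline assumption. He requires regular weights, and that no quotient $\prod_{i\in I}\delta_i/\prod_{j\in J}\delta_j$ with $I\ne J$, $|I|=|J|$, be algebraic or a cyclotomic twist of an algebraic character. Without such hypotheses even the inclusion $U_\tri\subset X_\tri(\overline r)$ is not evident. Fruttidoro \cite{Fr} conjectured it for $GL_n$ over $\Q_p$ and proved it for $n\le4$ and in some further cases.

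For a general split group, \cite[Theorem C]{CMQ} shows that at a point $(r,\delta)$ of $X_\tri(\overline r)$ there is a triangulation whose parameter is an algebraic twist of $\delta$. At sufficiently regular points of integral weight, that paper also constructs a local model and proves the Bruhat inequality in $(1)\Rightarrow(2)$.

Our main result is the following.

\begin{theorem}\label{thm:intro}
Conjecture \ref{conj} holds for all $G_0$, $K$, $\overline r$ and $z$. The corresponding statement holds for the $L$-group of any connected reductive group over $K$ (see Theorem \ref{thm:main}).
\end{theorem}

In particular every trianguline $r$ occurs on $X_\tri(\overline r)$, and trianguline varieties are functorial in the group (Corollary \ref{cor:funct}).

We outline the proof. Section \ref{sec:moduli} defines a moduli problem of triangulations and uses it to test membership in $X_\tri$ by formal arcs. This gives $(1)\Rightarrow(2)$. For the converse we must deform $z$ to points with generic parameter.

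Following \cite{BHS,Qian}, we view a $\pg$-module $D$ as $D[1/t]$ together with a Hodge filtration stable under Fontaine's operator $\nu$. Those papers rest on the fact that $\nu$ can be deformed freely along with the triangulated module $D[1/t]$. At a general point this fails, and Proposition \ref{prop:normal} measures the failure exactly. The objects $D[1/t]$ with given semisimplification are described by quadruples $(\phi,N,\xi,\nu)$ in $\Lie G$ subject to one equation
\[
\pi\nu=[\phi,N]+q(\xi),
\]
where $\pi$ is the projection to the cyclotomic part and $q$ is quadratic.

Once the Hodge filtration is added, we have no control on the dimension of the space of triangulated objects. We therefore forget the triangulation and keep only its parameter. Proposition \ref{prop:bound} shows that, for fixed weights, what remains has at most the expected dimension. To prove this we replace the forgotten Borel subgroup by a canonical parabolic subgroup. It is Kempf's optimal parabolic for $(\phi,N,\xi,\nu)$, where the four entries are given the weights $0,2,1,2$. Optimality is exactly what makes the equation transverse on each stratum. The bound then allows us to cross one wall of the weight space at a time (Proposition \ref{prop:member}). The deformation we obtain may start from another triangulation than the given one.

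Several ideas come from elsewhere. The vanishing of $H^2$ after inverting $t$ is used for a related purpose in \cite{Fr}. The successive approximation in Proposition \ref{prop:normal} is modelled on the classification of Demushkin groups \cite{Lab}. The strata are of the type introduced by Hesselink \cite{Hes}. The induction on simple reflections follows the description of the components of the Steinberg variety in \cite{BR}.

\subsection*{Notations and Conventions}
Put $E=\overline\Q_p\supset L$. Rigid spaces are over $L$, and their points are $E$-points. Groups and varieties are over $E$, with split models over $L$ understood when we work in families. By Weil restriction we take the base field to be $\Q_p$ from now on. Our $\pg$-modules and their cohomology are as in \cite{KPX}. A $\pg$-module over $E$ or over $E[\varpi]/\varpi^m$ comes from a finite-dimensional $L$-subalgebra. One over $E[[\varpi]]$ is a compatible system modulo the powers of $\varpi$. The cyclotomic character $\epsilon$ has weight $1$.

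Let $G$ be a connected reductive group with a Borel subgroup $B=TU$, where $T$ is a maximal torus and $U$ is unipotent. The Lie algebras are $\fg,\fb,\ft,\fu$, and the positive roots are those in $\fu$. Let $\Delta=\mathrm{Gal}(K'/\Q_p)$, with $K'\subset L$, act on $(G,B,T)$. For $P\in\{G,B,T,G\times T\}$ put $\LL P=P\rtimes\Delta$. An \emph{$\LL P$-object} is an exact tensor functor from $\Rep\LL P$ to $\pg$-modules, together with an identification of its restriction to $\Rep\Delta$ with $D_\rig$. A \emph{triangulation} of an $\LL G$-object $D$ is an $\LL B$-object inducing $D$. Its \emph{parameter} is the induced $\LL T$-object.

The Sen operator of an $\LL T$-object $\delta$ over a ring $A$ is an element $\wt(\delta)\in\ft\otimes A$, and ``generic'' has the same meaning as above. On $\ft$, let $\uparrow$ be the partial order generated by $k\uparrow s_\alpha k$ for positive roots $\alpha$ with $\alpha(k)\in\Z_{<0}$. For $\LL T$-objects over $E$ we write $\delta'\uparrow\delta$ if $\delta'[1/t]\cong\delta[1/t]$ and $\wt(\delta')\uparrow\wt(\delta)$.

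A \emph{family} is a rigid space $\cY$ carrying an $\LL G$-object $D$ and an $\LL T$-object $\delta$. We define $U_\tri^\gen\subset U_\tri\subset\cY$ as in Definition \ref{def:xtri}, and $X_\tri$ is the Zariski closure of $U^\gen_\tri$. The family is \emph{versal} if, at every point $y$, the completion of $\cY$ is formally smooth over the deformation groupoid of $(D_y,\delta_y)$.

In the setting of Definition \ref{def:xtri}, let $\Delta$ permute the factors of $G=G_0^\Sigma$. By Shapiro's lemma, $\LL G$-objects are $G_0$-valued $(\varphi,\Gamma_K)$-modules, and likewise for $B$ and $T$. The two definitions of $\uparrow$ agree. The family $\mathfrak X_{\overline r}\times\cT$ is versal. Indeed, the completed local rings of $\mathfrak X_{\overline r}$ are framed deformation rings, infinitesimal deformations of \'etale modules are \'etale, and modules of rank one come from characters (cf.\ \cite[\S3.6]{BHS}). For a non-split group, $\mathfrak X_{\overline r}$ is a framed deformation space of $L$-parameters. One takes for $\cT$ any space with a versal $\LL T$-object, for instance a framed deformation space for $\LL T$ twisted by an unramified character with values in $T^\Delta$.

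\section{A moduli problem for triangulations}\label{sec:moduli}

We first recall how to pass to linear algebra. Let $D$ be a $\pg$-module over $E$. Completing at $\zeta_{p^n}-1$ for large $n$ gives a free $E[[t]]$-module $D^+_\dif$. The Lie algebra of $\Gamma$ gives an operator $\nabla$ on it with $\nabla t=t(\nabla+1)$. For $c\in E$, let $D_c$ be the generalized $c$-eigenspace of $\nabla$. Then $\bigoplus_cD_c$ is a free graded $E[t]$-module with completion $D^+_\dif$. Put
\[
\omega(D)=\Big(\bigoplus_{c\in E}D_c\Big)\Big/(t-1).
\]
This vector space is graded by $E/\Z$, and the nilpotent part of $\nabla$ induces an operator $\nu$ on it. These data depend only on $D[1/t]$. The images $\Fil_c$ of the $D_c$ are $\nu$-stable and satisfy $\Fil_c\subset\Fil_{c+1}$. They form a separated exhaustive filtration of each graded piece.

We use the following standard facts. They come from Berger's description of $\pg$-modules by $B$-pairs \cite{Ber} and Fontaine's classification of $B_{\mathrm{dR}}$-representations \cite[\S3]{Fon}. See \cite[\S\S3.1--3.5]{BHS} and \cite[\S3]{Qian} for coefficients and for non-integral weights.
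\begin{itemize}
\item The modules $D[1/t]$ form a Tannakian category $\cC$ over $E$, with fiber functor $\omega$.
\item The functor $D\mapsto(D[1/t],\Fil)$ is an equivalence of exact tensor categories between $\pg$-modules and objects of $\cC$ with a $\nu$-stable filtration as above. Modules over an Artinian local $E$-algebra $R$ correspond to pairs with an action of $R$ for which all $\Fil_c/\Fil_{c-1}$ are free.
\end{itemize}

Let $\cG$ be the Tannakian group of $(\cC,\omega)$. It surjects onto $\Delta$. Let $\DD$ be the diagonalizable group with character group $E/\Z$. The grading is a homomorphism $\DD\to\cG$, and $\nu\in(\Lie\cG)^\DD$.

In the rest of this section $R$ is $E$ or $E[[\varpi]]$, and $\kappa$ is its fraction field. For $P\in\{G,B,T\}$, an $\LL P$-object over $R$ gives, via $\omega$, a trivial $P$-torsor. Once this is trivialized, the object is a pair $(\rho,\Fil)$. Here $\rho:\cG\to\LL P(R)$ is a homomorphism over $\Delta$, algebraic modulo each power of $\varpi$, and $\Fil$ is a $\rho(\nu)$-stable exact tensor filtration on $\Rep\LL P$. We write $\rho$ also for the induced map of Lie algebras.

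An element $k\in\ft$ has a class $\overline k$ in $\ft/X_*(T)=\Hom(\DD,T)$. It defines the filtration
\[
\Fil^k_cW=\bigoplus_{i\in\Z_{\ge0}}W^{k=c-i}.
\]
Let $M$ be the connected centralizer of $\overline k$ in $G$. Its roots are the $\alpha$ with $\alpha(k)\in\Z$. Put $B_M=B\cap M$, and let $\cW$ be the Weyl group of $M$.

\begin{lemma}\label{lem:split}
Every $\LL P$-object over $R$ has a trivialization with $\rho|_\DD=\overline k$ for some $k\in\ft$. In any such trivialization, $\Fil=m\,\Fil^{k'}$ for some $m\in(M\cap P)(R)$ and $k'\in k+X_*(T)$.
\end{lemma}

\begin{proof}
Let $\widetilde\DD\supset\DD$ be the pro-torus with character group $E$. The functor $W\mapsto\bigoplus_c\Fil_cW$ gives a $\widetilde\DD$-equivariant $P$-torsor over $R[t]$. Its fiber at $t=\varpi=0$ is a homomorphism $\widetilde\DD\to P$, which is conjugate to some $k\in\ft=\Hom(\widetilde\DD,T)$. Since $P$ is smooth and $\widetilde\DD$ is linearly reductive, the isomorphism with the torsor defined by $k$ lifts equivariantly to $R[[t]]$. So the filtration is split by a homomorphism $\widetilde\DD\to P$ over $R$ that extends $\rho|_\DD$ and is conjugate to $k$. This proves the first claim.

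If $\rho|_\DD=\overline k$, the splitting takes values in $M\cap P$, because $\widetilde\DD$ is connected and commutative. By rigidity of tori it is $(M\cap P)(R)$-conjugate to some $k'\in\ft$, and then $\overline{k'}=\overline k$.
\end{proof}

Thus an $\LL T$-object has the form $\delta=(\rho_\delta,\Fil^k)$, and
\begin{equation}\label{eq:wt}
\wt(\delta)=k+\rho_\delta(\nu).
\end{equation}
If $R=E$, then $\rho_\delta(\nu)$ is nilpotent and hence zero.

For $\LL G$-objects with $\rho|_\DD=\overline k$, the filtration is an $R$-point of a disjoint union $\cF$ of partial flag varieties of $M$. The stabilizer of $\Fil^{k'}$ is the parabolic subgroup of $M$ whose roots are those with $\alpha(k')\le0$. The Schubert cells of $\cF$ are the orbits $C_{k'}=B_M\Fil^{k'}$ for $k'\in k+X_*(T)$. The description of the Bruhat order by reflections gives
\begin{equation}\label{eq:bruhat}
C_{k'}\subset\overline{C_k}\iff k'\uparrow k.
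\end{equation}

Let $R=E$, and suppose that $\rho$ has values in $\LL B$ and $\rho|_\DD=\overline k$. Write $\overline\rho$ for its projection to $\LL T$. If $\Fil=b\,\Fil^{k'}$ with $b\in B_M$, the same formula defines a $\rho(\nu)$-stable filtration on $\Rep\LL B$. We get a triangulation with parameter $(\overline\rho,\Fil^{k'})$. By Lemma \ref{lem:split}, every triangulation arises in this way.

\begin{definition}\label{def:adapted}
A pair $D=(\rho,\Fil)$, $\delta=(\rho_\delta,\Fil^k)$ over $R$ is \emph{adapted} if, in suitable trivializations, $\rho$ has values in $\LL B(R)$, $\overline\rho=\rho_\delta$, $\rho|_\DD=\overline k$, and $\Fil\in C_k(\kappa)$.
\end{definition}

For $R=E$ this says that $D$ has a triangulation with parameter $\delta$. For $R=E[[\varpi]]$ the last condition concerns only the generic point.

We now define the moduli problem. Put $J=\LL(G\times T)$, and embed $\LL B$ in $J$ by the inclusion and the projection. The quotient $J/\LL B=G/U$ is quasi-affine. So there are a representation $\Lambda$ of $J$ and a vector $e\in\Lambda$ with stabilizer $\LL B$. Let $O\cong G/U$ be its orbit. Choose $J$-equivariant polynomial maps $\Pi_i:\Lambda\to\Lambda_i$, $i=1,2$, with zero sets $\overline O$ and $\overline O\setminus O$ respectively.

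Let $\Max(A)$ be an affinoid open in a family $\cY$. Evaluating $(D,\delta)$ on $\Lambda,\Lambda_1,\Lambda_2$ gives $\pg$-modules $\cD,\cD_1,\cD_2$ over $A$. The Herr complex of $\cD$ consists of flat $A$-modules and is quasi-isomorphic to a complex of finite projective $A$-modules in degrees $0,1,2$ \cite[\S4.4]{KPX}. Hence the functor $A'\mapsto H^0(\cD\otimes_AA')$ is represented by an affine $A$-scheme $Z$ of finite type.

\begin{definition}
Let $Z_\tri\subset Z$ be the locally closed subset on which the universal section $f$ satisfies the following conditions.
\begin{enumerate}
\item $\Pi_1(f)$ vanishes in $(\cD_1)^+_\dif/t^m$ for every $m$.
\item $\Pi_2(f)$ does not vanish in $(\cD_2)^+_\dif/t$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:lift}
Let $A\to R$ be a homomorphism of $L$-algebras. The map $\Spec\kappa\to\Spec A$ lifts to $Z_\tri$ if and only if the induced pair over $R$ is adapted.
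\end{lemma}

\begin{proof}
Kernels of maps of finite free $R$-modules commute with the limit over the quotients $R/\varpi^m$, and with localization. So the lifts to $Z$ are the vectors $f\in\Fil_0\Lambda_\kappa$ fixed by $(\rho,\rho_\delta)$. Such a lift lies in $Z_\tri$ exactly when $\Pi_1(f)=0$ and $\Pi_2(f)\notin\Fil_{-1}$. Equivalently, both $f$ and its class in $\Fil_0/\Fil_{-1}$ lie in $O$, the latter being viewed in $\Lambda_\kappa$ by a splitting.

Suppose $f\in O(\kappa)$ is fixed. By the Iwasawa decomposition we may change the trivialization so that $f=(1,\mu(\varpi)^{-1})e$ with $\mu\in X_*(T)$. (If $R=E$, take $f=e$.) Then $\rho$ has values in $\LL B(R)$, and $\overline\rho=\mu(\varpi)\rho_\delta\,\mu(\varpi)^{-1}$. Both $\overline\rho$ and $\rho_\delta$ have values in $\LL T(R)$ and surject onto $\Delta$, so $\mu$ is $\Delta$-invariant. Therefore $(1,\mu(\varpi))$ is central in $J$ and $\overline\rho=\rho_\delta$. The conditions on $f$ are equivalent to those on $e$. Conjugating by $U(R)$, which fixes $e$, we may also assume $\rho|_\DD=\overline k$.

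It remains to show that, in such a trivialization, $e$ gives a point of $Z_\tri$ if and only if $\Fil\in C_k(\kappa)$. Write $\Fil=b\,\Fil^{k'}$ with $b\in(U\cap M)(\kappa)$. Since $b$ fixes $e$, we may assume $b=1$. Now $(k,k)$ kills $e$. So the eigenspace decomposition of $e$ for $(k',k)$ is its weight decomposition for the cocharacter $(\eta,0)$, where $\eta=k'-k$. The condition on $e$ is thus that $\lim_{a\to\infty}(\eta(a),1)e$ exists in $O$. As $T\to G/U$ is a closed immersion, this holds if and only if $\eta=0$.
\end{proof}

An \emph{arc} through a point $y\in\Max(A)$ is an $L$-algebra homomorphism $A\to E[[\varpi]]$ reducing to $y$. We call it adapted if the induced pair is.

\begin{proposition}\label{prop:arcs}
Let $y$ be a point of a family $\cY$.
\begin{enumerate}
\item If $y$ lies in the Zariski closure of $U_\tri$, then $D_y$ has a triangulation with parameter $\delta'\uparrow\delta_y$.
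\item Suppose there is an adapted arc through $y$ along which $\mu(\wt(\delta))$ is non-constant for every nonzero $\mu\in X^*(T)$. Then $y\in X_\tri$.
\end{enumerate}
\end{proposition}

\begin{proof}
The image $Q$ of $Z_\tri$ in $\Spec A$ is constructible. By Lemma \ref{lem:lift}, its closed points are the points of $U_\tri\cap\Max(A)$. The closure of a constructible set commutes with flat base change. So the sets $\overline Q$ glue as $A$ varies, and they form the Zariski closure of $U_\tri$.

(1) There is a prime $\fp\in Q$ with $\dim A/\fp\le1$ that specializes to $y$. It lifts to a point of $Z_\tri$ with finite residue extension. Normalize $A/\fp$, complete above $y$, extend scalars to $E$, and extract a root of the uniformizer. This gives an arc through $y$ whose generic point lifts to $Z_\tri$. (If $\fp$ is maximal, take the constant arc.) By Lemma \ref{lem:lift} the arc is adapted. At $\varpi=0$, therefore, $\rho$ has values in $\LL B$, $\overline\rho=\rho_\delta$, and $\Fil\in\overline{C_k}$. Now apply \eqref{eq:bruhat}.

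(2) Let $\fp$ be the kernel of the arc. By Lemma \ref{lem:lift} we have $\fp\in Q$. So $Q$ contains the locus $g\neq0$ in $\Spec A/\fp$, for some nonzero $g\in A/\fp$. The countably many functions $\mu(\wt(\delta))-j$, with $\mu\ne0$ and $j\in\Z$, are nonzero in $A/\fp$.

Countably many nonzero elements of an affinoid domain are simultaneously nonzero at some point. Indeed, Noether normalization reduces this to a Tate algebra, where it follows from Baire's theorem for $\mathcal O_L^n$. Apply this to $g$, to the functions above, and to one further arbitrary nonzero function. We find that $U_\tri^\gen$ meets $\Max(A/\fp)$ in a Zariski dense subset. As $y\in\Max(A/\fp)$, we are done.
\end{proof}

\section{The properties of a quadratic model}\label{sec:model}

\subsection{A Quadratic Relation}
We identify objects of $\cC$ with representations $W$ of $\cG$, and put $H^1(W)=\Ext^1_\cC(E,W)$. There is a natural map
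\[
\loc_W:H^1(W)\to W^\DD/\nu W^\DD .
\]
It sends an extension to the class of $\nu e$, where $e$ is a $\DD$-invariant lift of $1\in E$.

\begin{lemma}\label{lem:coh}
The functor $H^1$ is right exact, and
\[
\dim H^1(W)=\dim W+\dim W^\cG,\qquad \dim\coker(\loc_W)=\dim\Hom_\cG(W,\epsilon).
\]
\end{lemma}

\begin{proof}
We use three results of \cite{Liu}. The Euler characteristic of a $\pg$-module $D$ is $-\mathrm{rank}\,D$. The space $H^2(D)$ is dual to $H^0(D^\vee(\epsilon))$. The cohomology of a torsion module $t^aD/t^bD$ is the $\Gamma$-cohomology of its localization at $\zeta_{p^n}-1$ for large $n$. In our notation the last one is the cohomology of the two-term complex given by $\nu$ on $\Fil_{-a}/\Fil_{-b}$.

Let $W$ correspond to $D[1/t]$. It follows that $H^i(t^{-c}D)$ is independent of $c$ for large $c$. It equals $W^\cG$ for $i=0$ and $H^1(W)$ for $i=1$. By duality, for large $c$ we have $H^2(t^{-c}D)=0$ and $H^2(t^cD)=\Hom_\cG(W,\epsilon)^\vee$. The vanishing gives right exactness and the first formula. The second formula follows from the exact sequence
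\[
H^1(t^{-c}D)\to H^1(t^{-c}D/t^cD)\to H^2(t^cD)\to0,
\]
whose first arrow is identified with $\loc_W$.
\end{proof}

For the rest of this section, fix an $\LL T$-object $\delta=(\rho_\delta,\Fil^k)$ over $E$. Let $S\subset\LL T\times\Gm$ be the image of $(\rho_\delta,\epsilon)$. It is reductive, since $S^\circ$ is a torus. Denote its two projections by $\iota:S\to\LL T$ and $\epsilon:S\to\Gm$. The character $\epsilon$ has infinite order and is trivial on $\DD$.

The successive extensions of representations of $S$ form a Tannakian subcategory $\cC_\delta\subset\cC$. Its group $\cG_\delta$ is an extension of $S$ by a pro-unipotent group $\cU$. Put $\ff=\Lie\cU$. Then $\nu\in\ff$, because $\Lie S$ has no nonzero nilpotent element. By \cite{HM} there is a splitting $\cG_\delta=\cU\rtimes S$ in which $S$ contains the image of $\DD$. We only consider splittings of this kind.

For a representation $W$ of $S$, let $W_\epsilon$ be its $\epsilon$-isotypic part and $\pi$ the projector onto it. Let $W'$ be the $\DD$-stable complement of $W^\DD$. Thus $W^S\oplus W_\epsilon\subset W^\DD$. The subspaces $W^\DD$ and $W'$ need not be $S$-stable.

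Let $\cA=\prod_\sigma\End(\sigma)$, the product over the irreducible representations of $S$. It acts on every representation of $S$, and the span of $S$ is dense in it. Let $a\mapsto a^*$ be the anti-involution of $\cA$ with $g^*=\epsilon(g)g^{-1}$ for $g\in S$. In a Lie algebra with an action of $S$ we have
\begin{equation}\label{eq:adj}
\pi[ax,y]=\pi[x,a^*y].
\end{equation}
Given $\theta\in\cA$ with $\theta^*=-\theta$, put $q(x)=\frac12\pi[x,\theta x]$. By \eqref{eq:adj},
\begin{equation}\label{eq:polar}
q(x+y)=q(x)+q(y)+\pi[x,\theta y].
\end{equation}
For a finite-dimensional Lie algebra $\fa$ with an action of $S$, define
\[
V(\fa)=\{(\phi,N,\xi,\nu)\in\fa^S\times\fa_\epsilon\times\fa'\times\fa^\DD:\ \pi\nu=[\phi,N]+q(\xi)\}.
\]
This is an affine space of dimension $\dim\fa^S+\dim\fa$, with coordinates $\phi$, $N$, $\xi$, $(1-\pi)\nu$.

\begin{proposition}\label{prop:normal}
One can choose the splitting, the element $\theta=-\theta^*$, and elements $\phi\in\ff^S$, $N\in\ff_\epsilon$, $\xi\in\ff'$ with the following properties.
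\begin{enumerate}
\item $\theta W'=W'$ for every representation $W$ of $S$.
\item For every finite-dimensional nilpotent Lie algebra $\fa$ with an action of $S$, evaluation at $(\phi,N,\xi,\nu)$ is a bijection from the set of continuous $S$-equivariant homomorphisms $\ff\to\fa$ onto $V(\fa)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: generators.} Since $H^1$ is right exact, $\Ext^2$ vanishes in $\cC_\delta$. As $S$ is reductive, this gives $H^2(\cU,E)=0$. So $\ff$ is the free pro-nilpotent Lie algebra on any closed $S$-stable complement of its closed commutator ideal \cite{LM}.

For irreducible $\sigma$ we have $H^1(\sigma)=\Hom_S(\ff^{\mathrm{ab}},\sigma)$, and $\loc_\sigma$ is evaluation at $\nu$. By Lemma \ref{lem:coh}, its image is $(1-\pi)\sigma^\DD$, and its kernel has the dimension of $\sigma^S\oplus\sigma_\epsilon\oplus\sigma'$. We can therefore choose $\phi\in\ff^S$, $N\in\ff_\epsilon$, $\xi\in\ff'$ so that evaluation at $(\phi,N,\xi,(1-\pi)\nu)$ is a bijection
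\[
H^1(\sigma)\to\sigma^S\oplus\sigma_\epsilon\oplus\sigma'\oplus(1-\pi)\sigma^\DD
\]
for all $\sigma$. Call such a triple a \emph{basis}. For a basis, freeness means that an equivariant homomorphism $\ff\to\fa$ amounts to an arbitrary choice of images of $\phi,N,\xi,(1-\pi)\nu$ in $\fa^S,\fa_\epsilon,\fa',(1-\pi)\fa^\DD$. So (2) will follow once we find a basis with $\pi\nu=[\phi,N]+q(\xi)$.

\emph{Step 2: the quadratic term.} Give weight $1$ to $\phi$, $N$ and the elements of $\cA\xi$, and weight $2$ to the elements of $\cA\nu$. Let $F^m\subset\ff$ be the closed span of the iterated brackets of total weight at least $m$. These ideals tend to $0$.

Since $\loc_\epsilon=0$, the element $\pi\nu$ lies in the closed commutator ideal. The $S$-module $\cA\xi$ contains neither the trivial character nor $\epsilon$, so $\pi$ kills $[\phi,\cA\xi]$ and $[N,\cA\xi]$. Using \eqref{eq:adj} we get
\[
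\pi\nu\equiv c[\phi,N]+\tfrac12\pi[\xi,\theta\xi]\pmod{F^3}
\]
for some $c\in E$ and $\theta\in\cA$. (Here and below, continuous linear maps between linearly compact spaces have closed image.) By \eqref{eq:adj} we may multiply $\theta$ on both sides by the projector onto $W'$, which is fixed by $*$. We may then replace $\theta$ by $(\theta-\theta^*)/2$. Thus $\theta^*=-\theta$ and $\theta W'\subset W'$.

\emph{Step 3: nondegeneracy.} Let $0\to\epsilon\to W\to\sigma\to0$ be a nonsplit extension in $\cC_\delta$, with $\sigma$ irreducible and $\nu W=0$. Then $\Hom_\cG(W,\epsilon)=\Hom_\cG(\sigma,\epsilon)$. By Lemma \ref{lem:coh}, the surjection $\coker(\loc_W)\to\coker(\loc_\sigma)$ is bijective. So the line $\epsilon$ lies in the image of $\loc_W$. Hence there is an extension $\widetilde W$ of $E$ by $W$ on which $\nu$ acts by a nonzero element of $\Hom(E,\epsilon)$. On $\widetilde W$ the ideal $F^3$ acts by zero and $\nu=\pi\nu$. Therefore
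\begin{equation}\label{eq:nonzero}
c[\phi,N]+q(\xi)\ne0\quad\text{in }\End(\widetilde W).
\end{equation}

By Step 1 we obtain such a $W$ by letting $\phi$ or $\xi$ act on $\epsilon\oplus\sigma$ through a nonzero element of $\Hom(\sigma,\epsilon)$ of the appropriate type, and the other generators by zero.

First take $\sigma=\epsilon$ and let $\phi$ act nontrivially. The group $\DD$ acts trivially on $\widetilde W$, so $\xi$ acts by zero. By \eqref{eq:nonzero}, $c\ne0$. Rescale $N$ so that $c=1$.

Next let $\xi$ act by a nonzero $\ell\in\Hom(\sigma,\epsilon)'$, that is, by a nonzero linear form on $\sigma'$. Then $[\phi,N]$ acts on $\widetilde W$ by zero, and $\xi$ acts as $\ell+\eta$ with $\eta\in\Hom(E,W)'=\sigma'$. By \eqref{eq:polar}, $q(\xi)$ acts as $\ell(\theta\eta)$. So no nonzero linear form on $\sigma'$ kills $\theta\sigma'$. This proves (1).

\emph{Step 4: higher terms.} For $m\ge3$, the ideal $F^m$ is the closed span of the $[x,F^{m-i}]$, with $x$ one of the elements given weight $i$ in Step 2. By \eqref{eq:adj} and (1),
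\[
\pi F^m=[\phi,(F^{m-1})_\epsilon]+[(F^{m-1})^S,N]+\pi[\xi,\theta(F^{m-1})']+\pi[\nu,(F^{m-2})^\DD].
\]
Modulo $F^{m+1}$ this remains true if $\phi,N,\xi$ are changed by elements of $F^2$ and $\nu$ by an element of $F^3$.

Suppose that $\Phi=\pi\nu-[\phi,N]-q(\xi)$ lies in $F^m$. Write
\[
\Phi\equiv[\phi,a_1]+[a_2,N]+\pi[\xi,\theta a_3]+\pi[\nu,a_4]\pmod{F^{m+1}},
\]
with the $a_i$ in the four spaces just displayed. Replace $(\phi,N,\xi,\nu)$ by
\[
(\phi+a_2,\ N+a_1,\ \xi+a_3,\ \exp(\ad a_4)\nu).
\]
The terms linear in the $a_i$ cancel $\Phi$ modulo $F^{m+1}$. The remaining terms lie in $F^{2m-2}\subset F^{m+1}$. So the new $\Phi$ lies in $F^{m+1}$.

In the limit we get a solution $(\phi,N,\xi,\Ad(g)\nu)$ of the equation, with $g\in\cU^\DD$. Modulo commutators, $\nu$ is unchanged and $\phi,N,\xi$ have changed by elements of $\cA(1-\pi)\nu$. So they still form a basis. Finally, conjugate the splitting and $\phi,N,\xi$ by $g^{-1}$.
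\end{proof}

We fix these choices.

\subsection{A Dimension Bound}
Let $S$ act on $G$ through $\iota$. Then $M=(G^\DD)^\circ$, and $\fg=\fm\oplus\fg'$ with $\fm=\Lie M$. Put $H=(G^S)^\circ\subset M$, $\fh=\Lie H=\fg^S$ and $B_H=B\cap H$.

The sum $\lambda_0$ of the positive coroots of $G$ commutes with $\LL T$, so it is a cocharacter of $H$. The parabolic subgroup it defines in $H$ is $B_H$. Thus $B_H$ is a Borel subgroup of the reductive group $H$. The action of $S$ on $\ft$ factors through $\Delta$, so $\ft_\epsilon=\ft'=0$.

Put $V=V(\fg)$ and $V^+=V(\fb)$. They carry actions of $H$ and $B_H$ respectively. In this subsection and the next, $(\phi,N,\xi,\nu)$ denote the coordinates of a point $v\in V$. For $v\in V^+$, let $\overline v=(\overline\phi,\overline\nu)$ be its image in $V(\ft)=\ft^S\times\ft$.

Let $\cB=M/B_M$. For $x\in\cB$, let $\fb_x\subset\fm$ be the corresponding Borel subalgebra. An element $\nu\in\fm$ is a vector field on $\cB$, and it vanishes at $x$ if and only if $\nu\in\fb_x$. Consider the closed subvariety
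\[
\cN=H\cdot\{(v,x)\in V^+\times\cB:\ \overline\nu=0,\ \nu\in\fb_x\}\subset V\times\cB .
\]

We will need the theory of instability, in the following form. Fix an $\LL G$-invariant norm on rational cocharacters of $G$, coming from a rational positive definite form on $X_*(T)$. For a rational cocharacter $\lambda$, subscripts $j$ and $\ge j$ denote sums of $\lambda$-weight spaces. Let $a\neq0$ be a vector in a representation $W$ of $G$, and suppose that $a\in W_{\ge2}$ for some $\lambda$. Call such a $\lambda$ \emph{optimal} if it has minimal norm.
\begin{itemize}
\item Optimal cocharacters exist. They all define the same parabolic subgroup $P(a)$, whose unipotent radical permutes them simply transitively. The stabilizer of $a$ is contained in $P(a)$ \cite[Theorem 3.4, Corollary 3.5]{Ke}.
\item If $\lambda$ is optimal and $a_2\in W_2$ is the leading component of $a$, then $P(a_2)=P(a)$ \cite[Proposition 1.9]{RR}.
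\end{itemize}

\begin{lemma}\label{lem:kempf}
Let $(v,x)\in\cN$. There is a rational cocharacter $\lambda$ of $H$ such that
\begin{gather}
\phi\in\fh_{\ge0},\qquad N\in\fg_{\epsilon,\ge2},\qquad\xi\in\fg'_{\ge1},\qquad\nu\in\fm_{\ge2},\label{eq:levels}\\
[\phi,\fg_{\epsilon,\ge2}]+[\fh_{\ge0},N]+\pi[\xi,\fg'_{\ge1}]+\pi[\fm_{\ge0},\nu]=\fg_{\epsilon,\ge2}.\label{eq:surj}
\end{gather}
\end{lemma}

\begin{proof}
Let $I_1$ be the smallest subspace of $\fg$ that contains $\xi$ and is stable under $S$ and $\ad\phi$. Define $I_2$ in the same way from $N$ and $\nu$. If both are zero, take $\lambda=0$.

Otherwise choose bases $(y_i)$ of $I_1$ and $(z_l)$ of $I_2$. Let $a$ be the tuple $(y_i\otimes y_i,\,z_l)_{i,l}$, a vector in a sum of copies of $\fg\otimes\fg$ and $\fg$. It has weights at least $2$ if and only if
\begin{equation}\label{eq:I}
I_1\subset\fg_{\ge1}\quad\text{and}\quad I_2\subset\fg_{\ge2}.
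\end{equation}
Up to $H$-conjugacy we have $\phi\in\fb$ and $N,\xi,\nu\in\fu$, so that $I_1+I_2\subset\fu$. Hence a conjugate of $\lambda_0$ satisfies \eqref{eq:I}, and $P=P(a)$ is defined.

The set of optimal cocharacters depends only on $(I_1,I_2)$. So the stabilizer of this pair in $\LL G$ preserves that set and normalizes $P$. The stabilizer contains $\iota(S)$, and its Lie algebra contains $\phi$. Thus $\phi\in\Lie P$. The reductive group $S$ normalizes some Levi subgroup of $P$, so it fixes the optimal cocharacter $\lambda$ with that centralizer. This $\lambda$ has values in $H$, and \eqref{eq:levels} holds.

Let $\phi_0,N_2,\xi_1,\nu_2$ be the components of the indicated weights. For \eqref{eq:surj} it is enough to show, for each rational $j\ge2$, that
\[
[\phi_0,\fg_{\epsilon,j}]+[\fh_{j-2},N_2]+\pi[\xi_1,\fg'_{j-1}]+\pi[\fm_{j-2},\nu_2]=\fg_{\epsilon,j}.
\]
Fix a nondegenerate $\LL G$-invariant symmetric form on $\fg$. It identifies the dual of $\fg_{\epsilon,j}$ with $\fg_{\epsilon^{-1},-j}\subset\fm$. Suppose that $f\in\fg_{\epsilon^{-1},-j}$ is orthogonal to the left side. Note that $\langle f,\pi y\rangle=\langle f,y\rangle$ for all $y\in\fg$. The elements
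\[
[f,\phi_0]\in\fg_{\epsilon^{-1},-j},\quad[f,N_2]\in\fh_{2-j},\quad[f,\xi_1]\in\fg'_{1-j},\quad[f,\nu_2]\in\fm_{2-j}
\]
are orthogonal to $\fg_{\epsilon,j}$, $\fh_{j-2}$, $\fg'_{j-1}$, $\fm_{j-2}$ respectively. So all four vanish.

The centralizer of $f$ is stable under $\ad\phi_0$. It is also stable under $S$, since $f$ is an eigenvector. The projection of $I_1$ to $\fg_1$ is generated by $\xi_1$ under $S$ and $\ad\phi_0$. Likewise, the projection of $I_2$ to $\fg_2$ is generated by $N_2$ and $\nu_2$. Hence $f$ centralizes both projections, and so it kills $a_2$. It follows that $f\in\Lie P(a_2)=\fg_{\ge0}$. Since $f$ has weight $-j<0$, it is zero.
\end{proof}

\begin{proposition}\label{prop:bound}
$\dim\cN\le\dim H+\dim U$.
\end{proposition}

\begin{proof}
For a rational cocharacter $\lambda$ of $H$, let $\cN_\lambda\subset V\times\cB$ be the locally closed subset defined by \eqref{eq:levels}, \eqref{eq:surj} and $\nu\in\fb_x$. By Lemma \ref{lem:kempf}, countably many sets $H\cdot\cN_\lambda$ cover $\cN$. As $E$ is uncountable, it suffices to bound each of them. The set $\cN_\lambda$ is stable under the parabolic subgroup of $H$ with Lie algebra $\fh_{\ge0}$. So we must show that
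\[
\dim\cN_\lambda\le\dim\fh_{\ge0}+\dim U.
\]

Let $\Omega=\{(\nu,x)\in\fm_{\ge2}\times\cB:\nu\in\fb_x\}$. The space $\fm_{\ge2}$ lies in the nilradical of the Lie algebra of some Borel subgroup of $M$. If $x$ is in an orbit of dimension $l$ for that subgroup, the nilradical meets $\fb_x$ in dimension $\dim\cB-l$. Hence $\dim\Omega\le\dim\cB$. Stratify $\Omega$ into smooth irreducible subvarieties $\Omega_i$ that are stable under the parabolic subgroup of $M$ with Lie algebra $\fm_{\ge0}$. Consider
\[
\Phi:\ \fh_{\ge0}\times\fg_{\epsilon,\ge2}\times\fg'_{\ge1}\times\Omega_i\to\fg_{\epsilon,\ge2},\qquad\Phi=\pi\nu-[\phi,N]-q(\xi).
\]
Differentiate in $\phi$, $N$, $\xi$ and along the orbit of $(\nu,x)$. By \eqref{eq:polar} and Proposition \ref{prop:normal}(1), the image of $d\Phi$ contains the left side of \eqref{eq:surj}. So $\Phi$ is smooth at the points of $\cN_\lambda$, all of which lie in $\Phi^{-1}(0)$. Therefore
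\[
\dim\cN_\lambda\le\dim\fh_{\ge0}+\dim\fg'_{\ge1}+\dim\cB.
\]
The subspace $\fg'_{\ge1}$ of $\fg'$ is isotropic, so $\dim\fg'_{\ge1}\le\frac12\dim\fg'$. Finally, $\frac12\dim\fg'+\dim\cB=\dim U$.
\end{proof}

\subsection{Crossing the Walls}
For $w\in\cW$, let $\cB_w=B_MwB_M/B_M$. Let $v\in V^+$, and suppose that no root of $M$ vanishes on $\overline\nu$. Then $\nu$ is $B_M$-conjugate to $\overline\nu$, and it has exactly one zero $x_w(\nu)$ in $\cB_w$.

\begin{definition}
Let $\widetilde Y_w\subset V^+\times\cB$ be the closure of the graph of $v\mapsto x_w(\nu)$. Put
\[
Y_w=\{(hv,hx,\overline v):\ h\in H,\ (v,x)\in\widetilde Y_w\}\subset V\times\cB\times V(\ft).
\]
\end{definition}

For $(v,x)\in\widetilde Y_w$ we have $x\in\overline{\cB_w}$ and $\nu\in\fb_x$. Moreover, the image of $\nu$ in $\fb_x/[\fb_x,\fb_x]=\ft$ is $w^{-1}\overline\nu$. Indeed, these closed conditions hold on the graph.

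The set $Y_w$ is the image of $H\times^{B_H}\widetilde Y_w$ under a proper map. This map is generically finite, because $H/B_H$ embeds in $\cB$ and a regular semisimple $\nu$ has finitely many zeros. So $Y_w$ is closed and irreducible, and
\[
\dim Y_w=\dim H/B_H+\dim V^+=\dim H+\dim B.
\]

\begin{lemma}\label{lem:fibers}
Every fiber of $\overline\nu:Y_w\to\ft$ has dimension at most $\dim Y_w-\dim\ft$.
\end{lemma}

\begin{proof}
The fiber over $0$ maps to $\cN$. This map has finite fibers, because $\overline\phi$ is conjugate to the semisimple part of $\phi$. So Proposition \ref{prop:bound} gives the claim over $0$.

Let $a\in\Gm$ act by $(a\phi,aN,a\xi,a^2\nu)$ on $V$ and $V(\ft)$, and trivially on $\cB$. This preserves $Y_w$, permutes the fibers, and contracts each point into the fiber over $0$. Now use upper semicontinuity of the local fiber dimension.
\end{proof}

Let $s\in\cW$ be a simple reflection, with root $\alpha$ and minimal parabolic subgroup $P_s\subset M$. Let $\ell_s(x)\cong\mathbb P^1$ be the fiber of $\cB\to M/P_s$ through $x$. If $\nu\in\fb_x$, the vector field $\nu$ is tangent to this line.

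\begin{lemma}\label{lem:codim}
Suppose $w<ws$. The closed subset $Y_w^0\subset Y_w$ on which $\nu$ vanishes identically along $\ell_s(x)$ has codimension at least $2$.
\end{lemma}

\begin{proof}
Put $\beta=w\alpha$, a positive root. The derivative of $\nu|_{\ell_s(x)}$ at $x$ is $-\beta(\overline\nu)$, so $Y_w^0$ lies over $\ker\beta$. By Lemma \ref{lem:fibers}, the part where another positive root of $M$ also kills $\overline\nu$ has codimension at least $2$. It remains to consider the points $(v,x)\in\widetilde Y_w$ for which $\pm\beta$ are the only roots of $M$ killing $\overline\nu$.

For such a point, $x\in\cB_{w'}$ with $w'\le w$ and $w'^{-1}\overline\nu=w^{-1}\overline\nu$. The stabilizer of $\overline\nu$ in $\cW$ is $\{1,s_\beta\}$, and $s_\beta w=ws>w$. Hence $w'=w$.

After conjugating $(\nu,x)$ by $B_M$ we have $\nu=\overline\nu+ce_\beta$, where $e_\beta$ is a root vector. The point $x$ is a zero of the semisimple part $\overline\nu$. The weights of $T$ on $\cB_w$ are the roots $\gamma>0$ with $w^{-1}\gamma<0$, and $\beta$ is not among them. So $x=wB_M$. This shows that $x$ is determined by $v$. It also shows that $\nu$ vanishes along $\ell_s(x)$ if and only if $c=0$, that is, if and only if $\nu$ is not a regular element of $\fm$.

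It now suffices to prove that the set of $v\in V^+$ with $\beta(\overline\nu)=0$ and $\nu$ not regular has codimension at least $2$. The first condition defines a hyperplane in the affine space $V^+$. Regularity is open, so we need just one point of this hyperplane with $\nu$ regular. In fact $\nu:V^+\to\Lie B_M$ is surjective. Given $\nu$, take $\xi=0$ and $\phi=d\lambda_0(1)\in\ft^S$. Then $\ad\phi$ is invertible on $\fb_\epsilon=\fu_\epsilon$, so we can solve $[\phi,N]=\pi\nu$ for $N$.
\end{proof}

\begin{proposition}\label{prop:member}
Let $v\in V(\fu)$, and let $x\in\overline{\cB_w}$ be a zero of $\nu$. Then $(v,x,0)\in Y_w$.
\end{proposition}

\begin{proof}
For $w=1$ this is clear, since $\widetilde Y_1=V^+\times\cB_1$. We assume the claim for $w$ and prove it for $ws>w$.

Let $\mathbb P\to Y_w$ be the $\mathbb P^1$-bundle whose fibers are the lines $\ell_s(x)$. It has a tautological section, given by $x$. The vector field $\nu$ is a section of the relative tangent bundle of $\mathbb P$, and it vanishes along the tautological section. Dividing by the equation of that divisor, we get a section of a line bundle of degree one on the fibers. Let $Y'\subset\mathbb P$ be its zero set.

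The map $Y'\to Y_w$ is an isomorphism away from $Y^0_w$, and its fibers over $Y^0_w$ are lines. Every component of $Y'$ has dimension at least $\dim Y_w$. By Lemma \ref{lem:codim}, no component lies over $Y_w^0$. Thus $Y'$ is irreducible.

Map $Y'$ to $V\times\cB\times V(\ft)$ by replacing $x$ with the chosen point of $\ell_s(x)$. For $v\in V^+$ with $\overline\nu$ regular, the second zero of $\nu$ on $\ell_s(x_w(\nu))$ is $x_{ws}(\nu)$. So a dense subset of $Y'$ maps into $Y_{ws}$. Hence all of $Y'$ does.

Now let $v\in V(\fu)$, and let $x\in\cB_{w'}$ be a zero of $\nu$, where $w'\le ws$. Since $\nu$ is nilpotent, each of its zeros on $\ell_s(x)$ has order at least two. There are two cases.

If $w'\le w$, then $(v,x,0)\in Y_w$ by induction. The fiber of $Y'$ above it contains $x$, because the zero has order at least two.

Otherwise $w's<w'$ and $w's\le w$, by the lifting property of the Bruhat order. The line $\ell_s(x)$ meets $\cB_{w's}$ in a single point $x'\neq x$. Both the line and the cell are stable under $\exp(E\nu)$, so $x'$ is a zero of $\nu$. By induction $(v,x',0)\in Y_w$. The field $\nu$ has two double zeros on the line, so it vanishes there. The fiber of $Y'$ above $(v,x',0)$ is therefore the whole line, which contains $x$.

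In both cases $(v,x,0)$ lies in the image of $Y'$, and hence in $Y_{ws}$.
\end{proof}

\section{The proof}

We can now prove the main theorem. Applied to $\cY=\mathfrak X_{\overline r}\times\cT$, it gives Theorem \ref{thm:intro}.

\begin{theorem}\label{thm:main}
Let $\LL G$ be any $L$-group, let $(\cY,D,\delta)$ be a versal family, and let $y$ be a point of $\cY$. The following are equivalent.
\begin{enumerate}
\item $y\in X_\tri$.
\item $y$ lies in the Zariski closure of $U_\tri$.
\item $D_y$ has a triangulation whose parameter $\delta'$ satisfies $\delta'\uparrow\delta_y$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is trivial, and $(2)\Rightarrow(3)$ is Proposition \ref{prop:arcs}(1). We prove $(3)\Rightarrow(1)$. Apply Section \ref{sec:model} to $\delta_y$, and put $k=\wt(\delta_y)$ and $k'=\wt(\delta')$.

\emph{The point of the model.} The triangulation gives $\rho:\cG\to\LL B$ with $\overline\rho=\rho_{\delta_y}$. It factors through $\cG_\delta=\cU\rtimes S$ and maps $\cU$ into $U$. As $S$ is reductive, after conjugating by $U$ we have $\rho|_S=\iota$. By Proposition \ref{prop:normal}, $\rho|_\cU$ corresponds to a point $v\in V(\fu)$. By Lemma \ref{lem:split}, the filtration $\Fil$ of $D_y$ lies in $C_{k'}$.

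Let $k_0\in\cW k$ be the element with $\alpha(k_0)\le0$ for all positive roots $\alpha$ of $M$, and write $k=wk_0$. Define $\mathrm{pr}:\cB\to\cF$ by $mB_M\mapsto m\,\Fil^{k_0}$. Let $w'$ be the shortest element with $k'=w'k_0$. Then $w'\le w$ by \eqref{eq:bruhat}, and $\mathrm{pr}:\cB_{w'}\to C_{k'}$ is a $B_M$-equivariant isomorphism. Since $\Fil$ is $\nu$-stable, we get $\Fil=\mathrm{pr}(x)$ for a zero $x\in\overline{\cB_w}$ of $\nu$.

By Proposition \ref{prop:member}, $(v,x,0)\in Y_w$. So there is $h\in H$ such that $(hv,hx)\in\widetilde Y_w$ and $\overline{hv}=0$. The element $h$ commutes with $\iota(S)$. Changing the trivialization of $D_y$ by $h$, we may therefore assume that $(v,x)\in\widetilde Y_w$, still with $v\in V(\fu)$ and $\rho|_S=\iota$.

\emph{The arc.} The variety $\widetilde Y_w$ is irreducible, and $\overline\nu:\widetilde Y_w\to\ft$ is surjective. Choose an irreducible curve in $\widetilde Y_w$ through $(v,x)$ and through a point at which $\mu(\overline\nu)\ne0$ for every nonzero $\mu\in X^*(T)$. Normalizing and completing, we get a point $(v_R,x_R)$ of $\widetilde Y_w$ over $R=E[[\varpi]]$ that lifts $(v,x)$. Each $\mu(\overline\nu_R)$ with $\mu\ne0$ is a nonzero element of $\varpi R$. In particular, the generic point of $x_R$ lies in $\cB_w$.

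Modulo $\varpi^m$, the point $v_R$ lies in $V(\fa_m)$, where
\[
\fa_m=\fu\otimes R/\varpi^m+\fb\otimes\varpi R/\varpi^m
\]
is a nilpotent Lie algebra over $E$. By Proposition \ref{prop:normal}, $v_R$ and $\iota$ define a homomorphism $\rho_R:\cG_\delta\to\LL B(R)$. It lifts $\rho$ and sends Fontaine's operator to $\nu_R$. The filtration $\mathrm{pr}(x_R)$ is stable under $\nu_R$. Thus
\[
D_R=(\rho_R,\mathrm{pr}(x_R)),\qquad\delta_R=(\overline{\rho_R},\Fil^k)
\]
is a deformation of $(D_y,\delta_y)$. It is adapted, because $\mathrm{pr}(\cB_w)=C_k$. By \eqref{eq:wt} we have $\wt(\delta_R)=k+\overline\nu_R$, so $\mu(\wt(\delta_R))$ is non-constant for every $\mu\ne0$.

By versality this deformation comes from an arc through $y$. Proposition \ref{prop:arcs}(2) now gives $y\in X_\tri$.
\end{proof}

\begin{cor}\label{cor:funct}
Keep the notation of Definition \ref{def:xtri}.
\begin{enumerate}
\item We have $U_\tri\subset X_\tri(\overline r)$. The image of $X_\tri(\overline r)$ in $\mathfrak X_{\overline r}$ is the set of all trianguline points.
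\item Let $f:G_0\to G_1$ be a homomorphism of split connected reductive groups over $\mathcal O_L$ that respects the chosen Borel subgroups and tori. Then $(r,\delta)\mapsto(f\circ r,f\circ\delta)$ maps $X_\tri(\overline r)$ into $X_\tri(f\circ\overline r)$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is immediate from Theorem \ref{thm:main}. The map in (2) is analytic and sends $U_\tri$ into $U_\tri$. So (2) follows from (1) for $G_1$.
\end{proof}

Part (2) applies even when no $f\circ\delta$ is regular, as for the adjoint representation of a group of rank at least two.

\begin{remark}\label{rem:compare}
For $GL_n$ and regular weights, \cite{Qian} attaches to a triangulation a point $x$ of a Steinberg variety $\bigcup_wX_w$. The companion points are indexed there by $\mathcal S(x)=\{w:x\in X_w\}$. Let $w_x$ be the relative position of the two flags of $x$. We claim that
\[
\mathcal S(x)=\{w:w\ge w_x\},
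\]
whatever the nilpotent operator of $x$ is. One inclusion is \cite[Lemma 2.2.4]{BHS}. The other can be read off from \cite[\S2.4]{BHS}, and it is also a special case of Proposition \ref{prop:member}. Take $\Delta$ trivial and $\delta$ a sufficiently general unramified character. Then $M=G$, $H=T$ and $\fg_\epsilon=0$, and $Y_w$ is the product of $\ft$ with the fiber of $X_w$ over the standard flag. By \eqref{eq:bruhat}, the criterion of \cite[Conjecture 1.2]{Qian} is therefore the strong linkage condition of Theorem \ref{thm:main}.
\end{remark}

\end{document}
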